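\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,a4wide,hyperref}

\newtheorem{defn}{Definition}[section]
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{theo}[defn]{Theorem}
\newtheorem{rk}[defn]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ii}{\mathrm{i}}

\title[Convergence of finite-mass maps]{Convergence of finite-mass maps of the plane under harmonic map and Landau--Lifshitz flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if a map $\R^2\to\Sph$ of degree $d$ differs from a constant by an $H^1$ function and has energy at most $4\pi(|d|+2)$, its evolution under the harmonic map heat flow or the damped Landau--Lifshitz flow converges in $L^2$ to a single harmonic map. We assume neither symmetry nor closeness to a harmonic map, and we allow bubbling: the bubble points converge too, and no energy escapes to spatial infinity. In degree one, every such solution collapses in finite or infinite time.
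\end{abstract}
\maketitle

\section{Introduction}

Consider a map $u:\R^2\to\Sph\subset\R^3$ with finite energy $E(u)=\frac12\int|\nabla u|^2$ and with tension field $\tau=\Delta u+|\nabla u|^2u$. We let it evolve by
\begin{equation}\label{LL}
\partial_tu=a\,\tau+b\,u\times\tau,\qquad a>0,\quad b\in\R.
\end{equation}
This is the harmonic map heat flow if $b=0$ and the damped Landau--Lifshitz flow in general. Its fixed points are the harmonic maps, which are rational functions of $x_1\pm\ii x_2$. Along suitable sequences of times, a solution splits into a harmonic map and finitely many bubbles, and a basic problem is to decide whether the limit depends on the sequence. The answer is sensitive to the domain. On the round sphere, Topping \cite{To} proved that the heat flow converges exponentially in $L^2$, with unique bubble points, when the limit and all bubbles have the same orientation. On the plane there is no spectral gap, and the corresponding statement is false: Gustafson, Nakanishi and Tsai \cite{GNT} found solutions of almost minimal energy whose scale oscillates forever. Their data decay very slowly.

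In this paper, we settle the problem on the plane, up to the energy of an additional pair of opposite bubbles, for maps of \emph{finite mass}. With $p=(0,0,1)$, these form the space
\[
\HH:=\{u:\R^2\to\Sph\mid u-p\in H^1(\R^2,\R^3)\}.
\]
Singularities can form in finite time \cite{RS}, so we work with Struwe solutions, which are restarted at finitely many singular times: see Definition \ref{def-struwe}.

We follow the strategy by which Deruelle and Kr\"oncke \cite{DK} proved the stability of ALE Ricci-flat metrics, another problem with a nontrivial family of fixed points and no spectral gap. They use a strong positivity of the linearized operator transverse to its kernel to get an $L^2$ bound that is uniform in time. This bound makes the dissipation integrable in time. A Hardy inequality then shows that the dissipation pays for the drift along the family of fixed points.

The main result reads as follows.

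\begin{theo}\label{main}
Let $a>0$ and $b\in\R$. Let $u_0\in\HH$ have degree $d$ and satisfy
\begin{equation}\label{threshold}
E(u_0)\le 4\pi(|d|+2),
\end{equation}
and let $u$ be a Struwe solution of \eqref{LL} starting from $u_0$. Then there are a harmonic map $Q\in\HH$, an integer $0\le k\le |d|-|\deg Q|$ and points $y_1,\dots,y_k\in\R^2$, not necessarily distinct, such that as $t\to\infty$:
\begin{itemize}
\item[(i)] $\|u(t)-Q\|_{L^2(\R^2)}\to0$;
\item[(ii)] when tested against bounded continuous functions,
\[
\tfrac12|\nabla u(t)|^2dx\longrightarrow\tfrac12|\nabla Q|^2dx+4\pi\sum_{j=1}^k\delta_{y_j},
\]
and $u(t)-Q\to0$ in $H^1$ outside every neighbourhood of $\{y_1,\dots,y_k\}$;
\item[(iii)] $E(u(t))=E(Q)+4\pi k+o(1/t)$.
\end{itemize}
Moreover, if $|d|=1$, then either $u$ becomes singular in finite time, or $Q\equiv p$, $k=1$ and
\begin{equation}\label{collapse}
\frac{\|\nabla u(t)\|_{L^\infty}}{\sqrt{\log t}}\longrightarrow\infty.
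\end{equation}
\end{theo}

To our knowledge, convergence to a nonconstant limit on the plane was previously known only under a symmetry assumption or for small perturbations of a harmonic map. In the equivariant class, we refer to \cite{GNT} for almost minimal energy and to Kim and Merle \cite{KM} for the heat flow with large energy. Without symmetry, D\'avila and Van Steirteghem \cite{DV} recently proved that the degree-one harmonic map is asymptotically stable under the heat flow for small, sufficiently decaying perturbations. For large data, Jendrej, Lawrie and Schlag \cite{JLS} showed that the heat flow approaches the set of multi-bubble configurations continuously in time, which does not single out a limit. Li and Zhao \cite{LZ} proved that solutions of \eqref{LL} with energy below $4\pi$ tend to constants.

The decay we require is close to the least possible. Wei, Zhang and Zhou \cite{WZZ} construct degree-one heat flows with data decaying like $|x|^{-\beta}$, for any $\beta\in(0,1)$, whose gradient tends to zero uniformly, so that all the energy escapes to infinity. For $\beta>1$ their solutions concentrate in infinite time, with $\|\nabla u\|_{L^\infty}\sim\log t$.

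\begin{rk}
It suffices that \eqref{threshold} holds at some time, with the degree at that time. Hence every solution in $\HH$ either converges as above or stays forever more than $8\pi$ above the minimal energy for its degree. We do not know what happens in the second case. We also leave open whether the rescaled bubbles are unique.
\end{rk}

Two things prevent a direct transfer of the argument of \cite{DK}. First, the solution may approach the boundary of the space of rational maps, so we cannot project it onto that space. We remove the kernel instead by working with $q=\partial_1u+u\times\partial_2u$, which vanishes exactly on holomorphic maps; this variable goes back to \cite{CSU,GNT}. It satisfies a strong positivity estimate on the whole range \eqref{threshold}, apart from its endpoint. Second, and more seriously, the Hardy inequality fails in the plane. The drift has a part that is linear in $q$, and the $L^2$ estimate only suggests that its size on the time interval $[2^n,2^{n+1}]$ is square summable in $n$. We need it to be summable, and we gain a factor $n^{-(1+\gamma)/2}$ with $\gamma>0$. The power $1/2$ comes from a comparison with the linear flow. The rest comes from Widman's hole-filling technique \cite{Wi}, run on a logarithmic scale with a Hardy inequality whose potential is supplied by the solution itself. No maximum principle is used, which is why $b$ is arbitrary.

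In physical terms, \eqref{LL} describes an isotropic planar ferromagnet. The harmonic maps are the Belavin--Polyakov solitons \cite{BP}, and the mass measures how much the total magnetization differs from that of the ground state. The last part of Theorem \ref{main} says that a single soliton of finite mass with energy at most $12\pi$ cannot survive.

Let us close with some related results. The small-energy form of our positivity estimate is due to Topping \cite{To}; see Liu and Yang \cite{LY} for an approach by the Bochner formula, and Waldron \cite{Wa} for more recent convergence results on the sphere. Finite-time singularities of almost holomorphic flows are studied in \cite{SW,HLS}. A counterpart of Theorem \ref{main} for the Yang--Mills flow is the parabolic gap theorem of Dayaprema and Waldron \cite{DW} on four-dimensional ALE spaces. There a Sobolev inequality is available, and their hypotheses rule out bubbling.

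Here is a plan of the paper. Section \ref{sec-analysis} fixes the notation. Section \ref{sec-harmonic} proves strong positivity, and Section \ref{sec-hardy} the Hardy inequality. Section \ref{sec-flow} contains the proof of (i)--(iii). The evolution equations are derived in Section \ref{sec-expansion} and the uniform $L^2$ bound in Section \ref{sec-L2}. The heart of the matter lies in Sections \ref{sec-decomp} and \ref{sec-hole}, where the two gains are obtained. Convergence follows in Section \ref{sec-conv}. Section \ref{sec-one} treats degree one.

\section{Maps of finite mass}

\subsection{Analysis on the plane}\label{sec-analysis}
We write $B_r$ for the disc of radius $r$ about the origin, $\|\cdot\|_s$ for the norm of $L^s(\R^2)$, and $f_B=\fint_Bf$ for the mean of $f$ over $B$. Repeated indices are summed.

\begin{defn}
For $u\in\HH$, set $h:=u-p$ and $\rho:=\frac12|h|^2=1-u_3$. The \textbf{mass} of $u$ is $M(u):=\int\rho$. The map is \textbf{regular} if $h\in H^m$ for all $m$.
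\end{defn}

\begin{defn}\label{def-struwe}
A map $u:[0,\infty)\to\HH$ is a \textbf{Struwe solution} of \eqref{LL} if there are times $0=T_0<\dots<T_N<T_{N+1}=\infty$ with the following properties. The function $h$ is continuous from $[0,\infty)$ to $L^2$ and from each $[T_i,T_{i+1})$ to $H^1$. On each $(T_i,T_{i+1})$, it is smooth with values in every $H^m$, and \eqref{LL} holds. For the least possible $N$, we call $T_1,\dots,T_N$ the singular times.
\end{defn}

Such solutions are produced by the construction of Struwe \cite{St}, extended to $b\neq0$ in \cite{GH,Ha}; see also \cite{LZ} for the plane. We only use the properties in the definition.

Let $u$ be regular. On vector fields $\xi$ along $u$ that are tangent to $\Sph$, we define a complex multiplication and a covariant derivative by
\[
\ii\xi:=u\times\xi,\qquad D_j\xi:=\partial_j\xi+(\xi\cdot\partial_ju)u.
\]
They commute with each other. A dot always denotes the real inner product of $\R^3$. We set
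\[
J:=u\cdot(\partial_1u\times\partial_2u),\qquad q:=\partial_1u+\ii\,\partial_2u,\qquad G:=|Dq|^2+|\nabla u|^2|q|^2,
\]
and we call $u$ holomorphic if $q=0$. The degree is the integer $\frac1{4\pi}\int J$, and
\begin{equation}\label{bogomolny}
|q|^2=|\nabla u|^2-2J,\qquad \tfrac12\|q\|_2^2=E(u)-4\pi\deg u.
\end{equation}
The definitions of $J$, $q$ and the degree, as well as \eqref{bogomolny}, make sense on all of $\HH$. Since $D_1\partial_2u=D_2\partial_1u$ and $[D_1,D_2]\xi=\xi\times(\partial_1u\times\partial_2u)=-\ii J\xi$, we have
\begin{equation}\label{factor}
\tau=(D_1-\ii D_2)q,\qquad (D_1+\ii D_2)(D_1-\ii D_2)=D_jD_j-J.
\end{equation}
The formal adjoint of $D_1-\ii D_2$ is $-(D_1+\ii D_2)$. Thus $\|\tau\|_2^2=\|Dq\|_2^2+\int J|q|^2$, that is,
\begin{equation}\label{bochner}
\int\Big(|Dq|^2+\tfrac12|\nabla u|^2|q|^2\Big)=\|\tau\|_2^2+\tfrac12\|q\|_4^4.
\end{equation}
We will often use the pointwise bounds $|\nabla|\xi||\le|D\xi|$ and $|\nabla q|^2\le G$, and Ladyzhenskaya's inequality $\|f\|_4^2\le C\|f\|_2\|\nabla f\|_2$.

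\begin{lemma}\label{trudinger}
There is a universal $C$ such that for every disc $B$, every $Y\subset B$ of positive measure and every $f\in H^1(B)$,
\[
\fint_Y|f-f_B|^2\le C\log\frac{e|B|}{|Y|}\int_B|\nabla f|^2.
\]
\end{lemma}
\begin{proof}
Let $\int_B|\nabla f|^2=1$. Trudinger's inequality \cite[Chapter 7]{GT} says that $\fint_Be^{|f-f_B|^2/C_0}\le C_0$ for a universal $C_0$. The mean over $Y$ of the same function is at most $C_0|B|/|Y|$, and Jensen's inequality concludes the proof.
\end{proof}

For $r\ge e$, let $\eta_r$ be the function equal to $0$ on $B_r$, to $1$ outside $B_{r^2}$, and to $\log(|x|/r)/\log r$ in between. Splitting $B_{r^2}\setminus B_r$ into annuli of ratio $e$, we find
\begin{equation}\label{logcut}
\|\nabla\eta_r\|_2^2=\frac{2\pi}{\log r},\qquad
\int|\nabla\eta_r|^2f^2\le\frac{C}{(\log r)^2}\sum_{0\le j\le\log r}\ \fint_{B_{r^2e^{-j}}}f^2.
\end{equation}

\subsection{The space of harmonic maps and strong positivity}\label{sec-harmonic}
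A harmonic map $v:\R^2\to\Sph$ of finite energy is holomorphic or antiholomorphic, it is rational, and $E(v)=4\pi|\deg v|$: see \cite{SU,EW}. If it is not holomorphic, then $\|q(v)\|_2^2\ge16\pi$ by \eqref{bogomolny}. We recall the compactness theorem for almost harmonic maps.

\begin{theo}[Struwe \cite{St}, Qing \cite{Qi}, Ding--Tian \cite{DT}]\label{compactness}
Let $u_m:\R^2\to\Sph$ be smooth maps with bounded energy and $\|\tau(u_m)\|_2\to0$. Then a subsequence converges to a harmonic map $v$ of finite energy, weakly in $H^1_{loc}$ and strongly in $H^1_{loc}$ away from a finite set. Along it, $\frac12|\nabla u_m|^2dx$ converges against $C_c(\R^2)$ to the sum of $\frac12|\nabla v|^2dx$ and finitely many point masses, each of which is a multiple of $4\pi$.
\end{theo}

The next result plays the part of the strong positivity of the Lichnerowicz operator in \cite{DK}.

\begin{theo}[Strong positivity]\label{positivity}
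For all $K,\epsilon>0$ there is a constant $C$ such that every regular $u\in\HH$ with $E(u)\le K$ and $\|q\|_2^2\le16\pi-\epsilon$ satisfies
\[
\int G\le C\|\tau\|_2^2,\qquad \|q\|_4^2\le C\|q\|_2\|\tau\|_2.
\]
\end{theo}
\begin{proof}
The second inequality follows from the first and Ladyzhenskaya's inequality. By \eqref{bochner}, the first one reduces to $\|q\|_4^4\le C\|\tau\|_2^2$. Suppose this fails along a sequence $u_m$. Both sides have the same scaling, so we can arrange that $\|q_m\|_4=1$ and $\|\tau_m\|_2\to0$. Then $|q_m|$ is bounded in $H^1$ by \eqref{bochner}. Summing the inequality
\[
\|f\|_{L^4(P)}^4\le C\|f\|_{L^2(P)}^2\|f\|_{H^1(P)}^2
\]
over a tiling by unit squares $P$, we find a square on which $\|q_m\|_{L^2(P)}\ge c>0$. After a translation, it does not depend on $m$.

Let $v$ be a limit given by Theorem \ref{compactness}. Then $q_m\to q(v)$ in $L^2_{loc}$ away from a finite set. As $\|q_m\|_4=1$, the functions $|q_m|^2$ do not concentrate on this set. So $q(v)\neq0$ and $\|q(v)\|_2^2\le16\pi-\epsilon$, which is impossible.
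\end{proof}

\subsection{A Hardy inequality}\label{sec-hardy}
For a regular map $u\in\HH$, let
\[
S:=\{x\in\R^2\mid u_3(x)\le0\},\qquad \mu_r:=\|h\|_{L^2(B_r)}.
\]
If $S$ is not too small, the potential $|\nabla u|^2$ restores the Hardy inequality up to a logarithm.

\begin{lemma}\label{hardy}
There is a universal $C$ with the following property. Let $B$ be a disc with $|B|\ge4M(u)$ and $|S\cap B|>0$, and let $Y\subset B$ have positive measure. Then for all $f\in H^1(B)$,
\[
\fint_Yf^2\le C\Big(\log\frac{e|B|}{|S\cap B|}+\log\frac{e|B|}{|Y|}\Big)\int_B\big(|\nabla f|^2+|\nabla u|^2f^2\big).
\]
\end{lemma}
\begin{proof}
Denote the first logarithm by $\Lambda$ and the last integral by $\mathcal I$. The function $F=f\max(u_3,0)$ vanishes on $S\cap B$, and $\int_B|\nabla F|^2\le2\mathcal I$. By Lemma \ref{trudinger} on $S\cap B$, we get $F_B^2\le C\Lambda\mathcal I$.

Since $|\{u_3<1/2\}|\le2M(u)$, the set $Y_0=B\cap\{u_3\ge1/2\}$ fills at least half of $B$. On this set $|f|\le2|F|$. Applying Lemma \ref{trudinger} on $Y_0$ to $F$ and then to $f$, we obtain
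\[
\fint_{Y_0}f^2\le C\Lambda\mathcal I,\qquad f_B^2\le C\Lambda\mathcal I.
\]
It remains to apply Lemma \ref{trudinger} to $f$ on $Y$.
\end{proof}

The following lemma shows that $S$ cannot be too small for an almost holomorphic map that differs noticeably from $p$.

\begin{lemma}\label{liouville}
There is a constant $C$, depending only on upper bounds for $M(u)$ and $E(u)$, such that for $R\ge4r>0$,
\[
\mu_r\le C\Big(\frac rR+R\|q\|_2+R^{1/2}|S\cap B_R|^{1/4}\Big).
\]
\end{lemma}
\begin{proof}
Let $w=(u_1+\ii u_2)/(1+\max(u_3,0))$, a complex-valued function with $|w|\le|h|$. Outside $S$, it is the stereographic coordinate of $u$, so $|h|\le2|w|$ and $|(\partial_1+\ii\partial_2)w|\le|q|$ there. Almost everywhere on $S$, we have $|\nabla w|\le C|\nabla u|$.

Let $\chi$ be a cutoff function supported in $B_R$, with $\chi=1$ on $B_{R/2}$ and $|\nabla\chi|\le C/R$. The function $\chi w$ is the convolution of $(\partial_1+\ii\partial_2)(\chi w)$ with $\Gamma=1/(2\pi(x_1+\ii x_2))$. On $B_r$, the term containing $\nabla\chi$ is at most $CR^{-2}\|w\|_{L^1(B_R)}\le C/R$. For the other terms we use Young's inequality:
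\[
\|w\|_{L^2(B_r)}\le C\frac rR+\|\Gamma\|_{L^1(B_{2R})}\|q\|_2+C\|\Gamma\|_{L^{4/3}(B_{2R})}\|\nabla u\|_{L^{4/3}(S\cap B_R)}.
\]
The two norms of $\Gamma$ are $CR$ and $CR^{1/2}$, and the last factor is at most $\|\nabla u\|_2|S\cap B_R|^{1/4}$. Finally,
\[
\mu_r\le2\|w\|_{L^2(B_r)}+2|S\cap B_R|^{1/2},\qquad |S\cap B_R|^{1/2}\le CR^{1/2}|S\cap B_R|^{1/4}.\qedhere
\]
\end{proof}

\section{Landau--Lifshitz flow}\label{sec-flow}

We rescale time so that the complex number $\nu:=a+\ii b$ has modulus one. Equation \eqref{LL} becomes $\partial_tu=\nu\tau$. Most of this section is devoted to the following statement.

\begin{theo}\label{regular}
Let $u$ solve \eqref{LL} on $[0,\infty)$, with $h$ smooth in time with values in every $H^m$, and assume that $\|q(0)\|_2^2<16\pi$. Then conclusions (i)--(iii) of Theorem \ref{main} hold with a holomorphic $Q\in\HH$ and $k=\deg u(0)-\deg Q$.
\end{theo}

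We fix such a solution until Theorem \ref{regular} is proved. Constants $C,c>0$ may depend on the solution, but not on time, radii or the integer $n$ introduced below.

\subsection{An expansion of the flow}\label{sec-expansion}
We have $D_tq=(D_1+\ii D_2)\partial_tu$. By \eqref{factor},
\begin{equation}\label{eq-q}
D_tq=\nu(D_jD_jq-Jq),\qquad \frac{d}{dt}\|q\|_2^2=-2a\|\tau\|_2^2.
\end{equation}
The degree is constant, so the energy decreases as well, and Theorem \ref{positivity} applies at all times with the same constant.

Next, let $X_1=\nu q$ and $X_2=-\ii\nu q$. The tangential part of $\partial_jX_j$ is $\nu\tau$. Its normal part is $-(X_j\cdot\partial_ju)u=-(\nu q\cdot q)u=-a|q|^2u$. Using $X_j\cdot p=-X_j\cdot h$, we get
\begin{align}
\partial_tu&=\partial_jX_j+a|q|^2u,\label{eq-u}\\
\partial_t\rho&=\partial_j(X_j\cdot h)-a(1-\rho)|q|^2.\label{eq-rho}
\end{align}
So the velocity is a divergence plus a term that is quadratic in $q$. The Jacobian moves as follows.

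\begin{lemma}\label{jacobian}
If $\phi$ is smooth and $\nabla\phi$ has compact support, then
\begin{align}
\Big|\frac d{dt}\int\phi J\Big|&\le C\|\nabla\phi\|_\infty\|\tau\|_2,\label{J1}\\
\Big|\frac d{dt}\int\phi J\Big|&\le C\|\nabla\phi\|_\infty\|q\|_2\|\tau\|_2+C\int\big(|\nabla^3\phi||q|+|\nabla^2\phi|G^{1/2}\big)|h|.\label{J2}
\end{align}
\end{lemma}
\begin{proof}
The pullback of the area form of $\Sph$ is closed in space-time. Hence
\[
\frac d{dt}\int\phi J=\int\partial_2\phi\,(\ii\partial_tu)\cdot\partial_1u-\int\partial_1\phi\,(\ii\partial_tu)\cdot\partial_2u,
\]
which gives \eqref{J1}. Now let $\psi$ be a first derivative of $\phi$. Since $\ii\partial_tu=(D_1-\ii D_2)(\ii\nu q)$ and $(D_1+\ii D_2)\partial_ju=D_jq$,
\[
\int\psi\,(\ii\partial_tu)\cdot\partial_ju=-\int\psi\,\ii\nu q\cdot D_jq-\int\partial_1\psi\,\ii\nu q\cdot\partial_jh-\int\partial_2\psi\,\nu q\cdot\partial_jh.
\]
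The first term is at most $C\|\psi\|_\infty\|q\|_2\|\tau\|_2$ by Theorem \ref{positivity}. In the other two we move $\partial_j$ off $h$, and we use that $|\nabla(\nu q)|^2$ and $|\nabla(\ii\nu q)|^2$ are at most $G$.
\end{proof}

\subsection{Uniform $L^2$ estimates}\label{sec-L2}

\begin{prop}[A priori $L^2$ estimate]\label{L2}
We have
\[
\sup_{t\ge0}\|h(t)\|_2^2+\int_0^\infty\|q\|_2^2\,dt+\int_0^\infty(1+t)\|\tau\|_2^2\,dt<\infty,\qquad \lim_{t\to\infty}t\|q(t)\|_2^2=0.
\]
\end{prop}
\begin{proof}
Write $M=M(u(t))$. As $0\le\rho\le2$, we have $\|\rho\|_2^2\le2M$. We integrate \eqref{eq-rho} and use Theorem \ref{positivity}:
\[
M'+a\|q\|_2^2=a\int\rho|q|^2\le C\sqrt M\,\|q\|_2\|\tau\|_2\le\frac a2\|q\|_2^2+CM\|\tau\|_2^2.
\]
By \eqref{eq-q}, $\|\tau\|_2^2$ is integrable in time. Gronwall's lemma bounds $M$, and then $\|q\|_2^2$ is integrable. It is also nonincreasing, hence $o(1/t)$. Finally, \eqref{eq-q} and an integration by parts in time give $2a\int_0^\infty t\|\tau\|_2^2\,dt\le\int_0^\infty\|q\|_2^2\,dt$.
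\end{proof}

For $n\ge2$ we set $A_n:=\|q(2^{n-1})\|_2$. By monotonicity of $\|q\|_2$ and Proposition \ref{L2},
\begin{equation}\label{tails}
\epsilon_N:=\Big(\sum_{n\ge N}2^nA_n^2\Big)^{1/2}\longrightarrow0\qquad\text{as }N\to\infty.
\end{equation}
We also need a first, rough localization of the energy.

\begin{lemma}\label{exterior}
For all sufficiently large $R$ and all $t\ge0$,
\[
\int_{|x|\ge R}|\nabla u(t)|^2\le\frac{C\sqrt{\log(2+t)}}{R}+\|q(t)\|_2^2.
\]
\end{lemma}
\begin{proof}
Take $0\le\phi\le1$ with $\phi=0$ on $B_{R/2}$, $\phi=1$ outside $B_R$ and $|\nabla\phi|\le C/R$. For large $R$, we have $u_3(0)>0$ on the support of $\phi$. There $J\,dx$ is the differential of $(u_1du_2-u_2du_1)/(1+u_3)$, so at time zero
\[
\Big|\int\phi J\Big|\le\frac CR\|h\|_2\|\nabla u\|_2\le\frac CR.
\]
Proposition \ref{L2} and the Cauchy--Schwarz inequality give $\int_0^t\|\tau\|_2\le C\sqrt{\log(1+t)}$. Now integrate \eqref{J1} in time and use $|\nabla u|^2=2J+|q|^2$.
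\end{proof}

\subsection{A decomposition on dyadic time intervals}\label{sec-decomp}
In this subsection and the next one, we write
\[
T=2^n,\qquad A=A_n,\qquad \ell=T^{1/8},\qquad I=[3T/4,3T].
\]
By \eqref{eq-q} and \eqref{tails},
\begin{equation}\label{dyadic}
\sup_{t\ge T/2}\|q(t)\|_2\le A\le CT^{-1/2},\qquad \int_{T/2}^\infty\|\tau\|_2^2\,dt\le CA^2.
\end{equation}
Thus the integral of $G$ over $\R^2\times I$ is at most $CA^2$. We show that only a fraction of order $1/n$ of this bound is spent in $B_\ell$. The proof splits $q$ into a solution of the linear flow, cut off near the origin, and a small remainder.

\begin{prop}\label{decomposition}
For all sufficiently large $n$ and all $\varrho\ge1$,
\[
\int_I\int_{B_\ell}G\,dx\,dt\le\frac{CA^2}{n},\qquad \int_I\fint_{B_\varrho}|q|^2\,dx\,dt\le CA^2.
\]
\end{prop}
\begin{proof}
Choose $t_0\in[T/2,3T/4]$ with $\|\tau(t_0)\|_2^2\le CA^2/T$. Let $\zeta_0=q_1(t_0)+\ii q_2(t_0)$ be the complex function formed from the first two Cartesian components of $q(t_0)$. By Theorem \ref{positivity},
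\[
\|\nabla\zeta_0\|_2\le CAT^{-1/2},\qquad \|\zeta_0\|_4\le\|q(t_0)\|_4\le CAT^{-1/4}.
\]
Let $\zeta$ solve $\partial_t\zeta=\nu\Delta\zeta$ with $\zeta(t_0)=\zeta_0$. Since $a>0$, the kernel of this equation has Gaussian bounds. They give $\|\zeta(t)\|_\infty\le C(t-t_0)^{-1/4}\|\zeta_0\|_4$ and $\|\nabla\zeta(t)\|_\infty\le C(t-t_0)^{-1/2}\|\nabla\zeta_0\|_2$. Consequently,
\begin{equation}\label{linear}
\int_{t_0}^{3T}\|\zeta\|_\infty^2\,dt\le CA^2,\qquad\int_{t_0}^{3T}\|\nabla\zeta\|_\infty\,dt\le CA.
\end{equation}

Let $e_1=(1,0,0)$ and let $\mathbf e=e_1-u_1u$ be its tangential projection. Then $D_j\mathbf e=-u_1\partial_ju$, and similarly for $D_t$. We define
\[
\sigma:=\eta_\ell\,\mathbf e,\qquad \xi:=q-\zeta\sigma.
\]
We have $|\sigma|\le\eta_\ell$ and $|D_t\sigma|\le|\tau|$. By \eqref{logcut} and Lemma \ref{exterior}, on $[t_0,3T]$,
\begin{equation}\label{sigma}
\|D\sigma\|_2+\|\eta_\ell\nabla u\|_2\le Cn^{-1/2}.
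\end{equation}
The vectors $\mathbf e$ and $\ii\mathbf e$ differ from $(1,0,0)$ and $(0,1,0)$ by at most $|h|$, and $|q_3|=|q\cdot h|\le|q||h|$. So $|q-\zeta_0\mathbf e|\le3|h||q|$ at time $t_0$, and
\begin{equation}\label{initial}
\|\xi(t_0)\|_2\le\big(|B_{\ell^2}|^{1/4}+3\|h(t_0)\|_4\big)\|q(t_0)\|_4\le CAT^{-1/8}\le CAn^{-1/2}.
\end{equation}

We now compute the evolution of $\|\xi\|_2^2$ from \eqref{eq-q} and the equation of $\zeta$. After an integration by parts, the two terms containing $\nu\,\partial_j\zeta\,\sigma\cdot D_j\xi$ cancel, and we are left with
\begin{align*}
\frac12\frac d{dt}\|\xi\|_2^2+a\int\big(|D\xi|^2+J|\xi|^2\big)
={}&-\int\nu\zeta D_j\sigma\cdot D_j\xi-\int J\,\nu\zeta\sigma\cdot\xi\\
&+\int\nu\,\partial_j\zeta\,D_j\sigma\cdot\xi-\int\zeta D_t\sigma\cdot\xi.
\end{align*}
Put $\mathcal N^2=\int(|D\xi|^2+|\nabla u|^2|\xi|^2)$. On the left, we use $J=\frac12(|\nabla u|^2-|q|^2)$ and
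\[
\int|q|^2|\xi|^2\le\|q\|_4^2\|\xi\|_4^2\le C\|\tau\|_2\|\xi\|_2\,\mathcal N.
\]
On the right, the first two terms are at most $Cn^{-1/2}\|\zeta\|_\infty\mathcal N$, by \eqref{sigma} and $|J|\le|\nabla u|^2$. Young's inequality then yields
\[
\frac d{dt}\|\xi\|_2^2+\frac a2\mathcal N^2\le C\|\tau\|_2^2\|\xi\|_2^2+\frac Cn\|\zeta\|_\infty^2+C\big(n^{-1/2}\|\nabla\zeta\|_\infty+\|\zeta\|_\infty\|\tau\|_2\big)\|\xi\|_2.
\]
Let $Z=\sup_{[t_0,3T]}\|\xi\|_2$. We integrate and use \eqref{dyadic}, \eqref{linear} and \eqref{initial}:
\[
Z^2+\int_{t_0}^{3T}\mathcal N^2dt\le\frac{CA^2}n+CA^2Z^2+C\big(n^{-1/2}A+A^2\big)Z.
\]
Since $A\le CT^{-1/2}$, for large $n$ this implies
\begin{equation}\label{remainder}
Z^2+\int_{t_0}^{3T}\mathcal N^2dt\le\frac{CA^2}{n}.
\end{equation}

On $B_\ell$ we have $\xi=q$, so the first estimate follows. For the second one, we claim that
\[
\fint_{B_\varrho}|q|^2\le2\|\zeta\|_\infty^2+2\fint_{B_\varrho}|\xi|^2\le2\|\zeta\|_\infty^2+\frac{CZ^2}T+Cn\,\mathcal N^2.
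\]
This is clear if $\varrho\ge\sqrt T$. Otherwise it is Lemma \ref{trudinger} for $f=|\xi|$, $B=B_{\sqrt T}$ and $Y=B_\varrho$. We integrate over $I$ and conclude by \eqref{linear} and \eqref{remainder}.
\end{proof}

\subsection{A hole-filling iteration}\label{sec-hole}
Proposition \ref{decomposition} and the Hardy inequality would gain a factor $1/n$ on a fixed disc, which just fails to make the drift summable. The next result improves the exponent. The weight $\mu_r^2$ is there because the Hardy inequality degenerates when $u$ is close to $p$.

\begin{prop}\label{key}
There are $\gamma\in(0,1/2]$ and $n_0$ such that for all $n\ge n_0$, $r\ge e$ and $1\le\varrho\le r$,
\[
\int_{2^n}^{2^{n+1}}\mu_r(t)^2\Big(\fint_{B_\varrho}|q|^2+\int_{B_r}G\Big)dt\le C\Big(\frac{\log r}{n}\Big)^{1+\gamma}A_n^2.
\]
\end{prop}
\begin{proof}
Let $\delta=(\log r)/n\ge1/n$. By Proposition \ref{decomposition}, Theorem \ref{positivity} and \eqref{dyadic}, the time integral of the bracket is at most $CA^2$. Since $\mu_r$ is bounded, we may assume that $\delta\le\delta_0$ for a small constant $\delta_0$. For the same reason, the times at which $\mu_r<\delta$ contribute at most $C\delta^2A^2$.

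To treat the other times, let $0\le\chi\le1$ be supported in the interior of $I$, with $\chi=1$ on $[T,2T]$ and $|\chi'|\le C/T$. Define
\[
\psi(t):=\chi(t)\min\big\{1,\max\{0,2\mu_r(t)/\delta-1\}\big\}.
\]
Then $\psi=1$ at all times of $[T,2T]$ at which $\mu_r\ge\delta$, and $\mu_r\ge\delta/2$ on the support of $\psi$. As $|\mu_r'|\le\|\partial_tu\|_2=\|\tau\|_2$, we have $|\psi'|\le C/T+2n\|\tau\|_2$.

\emph{Step 1: the Hardy inequality holds on the support of $\psi$.}
Let $R=C_1r/\delta$. We fix $C_1\ge4$ so large that $|B_R|\ge4\sup_tM(u(t))$ and that the term $Cr/R$ in Lemma \ref{liouville} is at most $\delta/8$. Since $1/n\le\delta$,
\begin{equation}\label{logR}
\frac{\log R}{n}\le C\delta\log\frac e\delta.
\end{equation}
Hence $R\le\ell$ if $\delta_0$ is small. For $t\in I$, the term $CR\|q\|_2$ in Lemma \ref{liouville} is then at most $CT^{-3/8}$, which is less than $\delta/8$ for $n\ge n_0$. On the support of $\psi$, that lemma therefore gives
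\[
|S\cap B_R|\ge c\,\delta^4R^{-2}\ge cR^{-6}.
\]
Set $\mathcal D(s):=\int\psi(t)\int_{B_s}G\,dx\,dt$. Lemma \ref{hardy} for $f=|q|$ now shows that
\begin{equation}\label{hardy-time}
\int\psi\fint_{B_{s'}}|q|^2\,dx\,dt\le C\,\mathcal D(s)\log s\qquad\text{whenever }s\ge R\text{ and }1\le s'\le s.
\end{equation}

\emph{Step 2: filling the hole.}
Let $s\ge R$ with $s^2\le\ell$, and let $\eta=1-\eta_s$. By \eqref{eq-q},
\[
\frac12\frac d{dt}\int\eta|q|^2+\frac a2\int\eta\,G\le\int|\nabla\eta||q||Dq|+\frac a2\|q\|_4^4.
\]
We multiply by $\psi$ and integrate in time. Theorem \ref{positivity} gives $\int\eta|q|^2\le C\ell\|q\|_4^2\le C\ell A\|\tau\|_2$ on $I$. So by \eqref{dyadic},
\[
\int|\psi'|\int\eta|q|^2\,dx\,dt+\int\psi\|q\|_4^4\,dt\le C\big(\ell T^{-1/2}A^2+n\ell A^3+A^4\big)\le CT^{-1/4}A^2.
\]
By \eqref{logcut} and \eqref{hardy-time} with $s^2$ in place of $s$, we also have
\[
\int\psi\int|\nabla\eta|^2|q|^2\,dx\,dt\le C\mathcal D(s^2).
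\]
Since $\nabla\eta$ is supported in the annulus between the radii $s$ and $s^2$, it follows that
\begin{align*}
\mathcal D(s)&\le C_2\,\mathcal D(s^2)^{1/2}\big(\mathcal D(s^2)-\mathcal D(s)\big)^{1/2}+CT^{-1/4}A^2\\
&\le\tfrac12\mathcal D(s^2)+\tfrac12C_2^2\big(\mathcal D(s^2)-\mathcal D(s)\big)+CT^{-1/4}A^2.
\end{align*}
Define $\beta\in(0,1]$ by $2^{-\beta}=(1+C_2^2)/(2+C_2^2)$. Rearranging, we arrive at
\begin{equation}\label{fill}
\mathcal D(s)\le2^{-\beta}\mathcal D(s^2)+CT^{-1/4}A^2.
\end{equation}

\emph{Step 3: iteration.}
Let $j\ge0$ be the largest integer with $R^{2^j}\le\ell$. Then $2^{-j}\le C(\log R)/n$. We apply \eqref{fill} $j$ times and use $\mathcal D(\ell)\le CA^2/n$ from Proposition \ref{decomposition}:
\[
\mathcal D(R)\le C\Big(\frac{\log R}n\Big)^\beta\frac{A^2}{n}+CT^{-1/4}A^2\le C\Big(\frac{\log R}n\Big)^\beta\frac{A^2}{n}.
\]
Together with \eqref{hardy-time} for $s=R$ and with \eqref{logR}, this gives
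\[
\int\psi\Big(\fint_{B_\varrho}|q|^2+\int_{B_r}G\Big)dt\le C\Big(\frac{\log R}n\Big)^{1+\beta}A^2\le C\delta^{1+\beta/2}A^2.
\]
The proposition follows with $\gamma=\beta/2$.
\end{proof}

\subsection{Convergence}\label{sec-conv}

\begin{proof}[Proof of Theorem \ref{regular}]
We start with a summation principle. If a nonnegative function $f$ of time satisfies $\int_{2^n}^{2^{n+1}}f^2dt\le K^2n^{-1-\gamma}A_n^2$ for all $n\ge N$, then two applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{sum}
\int_{2^N}^\infty f\,dt\le K\sum_{n\ge N}n^{-(1+\gamma)/2}\,2^{n/2}A_n\le CKN^{-\gamma/2}\epsilon_N.
\end{equation}
Let $\Xi_r=\big(\fint_{B_r}|q|^2+\int_{B_r}G\big)^{1/2}$. We use Proposition \ref{key} and \eqref{sum} for $t\ge2^{n_0}$, and the bound $\Xi_r\le C(\|q\|_2+\|\tau\|_2)$ for earlier times. This yields
\begin{equation}\label{drift}
\int_0^\infty\mu_r\,\Xi_r\,dt\le C\log r\qquad\text{for all }r\ge e.
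\end{equation}

\emph{Step 1: $h(t)$ converges in the sense of distributions.}
Let $\varphi\in C_c^\infty(B_r,\R^3)$ with $r\ge e$, and let $y(t)=\int\varphi\cdot h(t)$. Then $|y|\le C_\varphi\mu_r$, and \eqref{eq-u} gives $|y'|\le C_\varphi(\Xi_r+\|q\|_2^2)$. Therefore
\[
\big|(y|y|)'\big|\le C_\varphi\big(\mu_r\Xi_r+\|q\|_2^2\big).
\]
The right-hand side is integrable by \eqref{drift} and Proposition \ref{L2}. So $y(t)$ has a limit.

\emph{Step 2: no mass escapes to infinity.}
By \eqref{eq-rho} and $|1-\rho|\le1$,
\begin{equation}\label{massflux}
\frac d{dt}\int\eta_r\rho\le Cf_r+\|q\|_2^2,\qquad f_r:=\mu_{r^2}\big\||\nabla\eta_r|\,q\big\|_2.
\end{equation}
Let $r$ be large and $N=\lceil\log r\rceil$. As $|\nabla\eta_r|\le1/r$, Proposition \ref{L2} gives
\[
\int_0^{2^N}f_r\,dt\le Cr^{-1}2^{N/2}\le Cr^{-1/2}.
\]
For $n\ge N$, we combine \eqref{logcut} with Proposition \ref{key} for the radius $r^2$ to get
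\[
\int_{2^n}^{2^{n+1}}f_r^2\,dt\le\frac{C}{\log r}\Big(\frac{\log r}n\Big)^{1+\gamma}A_n^2=C(\log r)^\gamma\, n^{-1-\gamma}A_n^2.
\]
By \eqref{sum}, $\int_{2^N}^\infty f_r\,dt\le C\epsilon_N$. Hence $\int_0^\infty f_r\,dt\to0$ as $r\to\infty$. Integrating \eqref{massflux} from any time $t_1$, we obtain
\[
\limsup_{r\to\infty}\ \sup_{t\ge t_1}\int_{|x|\ge r^2}\rho(t)\le\int_{t_1}^\infty\|q\|_2^2\,dt,
\]
and the right-hand side tends to zero as $t_1\to\infty$.

Since $h(t)$ is bounded in $H^1$, Rellich's theorem and Steps 1 and 2 show that $u(t)-Q\to0$ in $L^2$, and weakly in $H^1$, for some $Q\in\HH$. This is (i). Moreover $q(t)\rightharpoonup q(Q)$ weakly in $L^2$, so $q(Q)=0$.

\emph{Step 3: the energy density converges.}
Let $\phi$ be smooth with $\nabla\phi$ supported in $B_1$, and let $\phi_r=\phi(\cdot/r)$ for $r\ge e$. By \eqref{J2}, Proposition \ref{L2} and \eqref{drift},
\begin{equation}\label{Jvar}
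\int_0^\infty\Big|\frac d{dt}\int\phi_rJ\Big|\,dt\le C_\phi\int_0^\infty\Big(\frac{\|q\|_2\|\tau\|_2}{r}+\frac{\mu_r\Xi_r}{r^2}\Big)dt\le\frac{C_\phi}r.
\end{equation}
Every function in $C_c^\infty(\R^2)$ is of the form $\phi_r$, and $\frac12|\nabla u|^2-J=\frac12|q|^2$ tends to zero in $L^1$. Thus $\frac12|\nabla u(t)|^2dx$ converges against $C_c(\R^2)$ to a measure $\mathfrak m$. Choosing $0\le\phi\le1$ equal to $0$ on $B_{1/2}$ and to $1$ outside $B_1$, we also get from \eqref{Jvar} that
\[
\limsup_{t\to\infty}\frac12\int_{|x|\ge r}|\nabla u(t)|^2\le\int\phi_rJ(0)+\frac Cr\longrightarrow0\qquad\text{as }r\to\infty.
\]
So the convergence holds against bounded continuous functions, and $\mathfrak m(\R^2)=4\pi\deg u(0)$ by \eqref{bogomolny}.

To identify $\mathfrak m$, we apply Theorem \ref{compactness} along times $t_m\to\infty$ with $\|\tau(t_m)\|_2\to0$. It shows that $Q$ is harmonic and that $\mathfrak m=\frac12|\nabla Q|^2dx+4\pi\sum_{j=1}^k\delta_{y_j}$. Comparing total masses, we find $k=\deg u(0)-\deg Q$. If $\phi\ge0$ is bounded, continuous and vanishes at the points $y_j$, then $\int\phi|\nabla u(t)|^2\to\int\phi|\nabla Q|^2$. With weak convergence, this gives $\int\phi|\nabla(u(t)-Q)|^2\to0$ and completes the proof of (ii). Finally, (iii) follows from \eqref{bogomolny} and Proposition \ref{L2}.
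\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, (i)--(iii)]
Equation \eqref{LL} is invariant under reflections of $\R^2$, so we may assume that $d\ge0$. Consider the two quantities
\[
E_\pm(u):=E(u)\pm4\pi\deg u=\tfrac12\|\partial_1u\mp u\times\partial_2u\|_2^2.
\]
On each interval $[T_i,T_{i+1})$, the degree is constant and $E$ is nonincreasing. As $t$ increases to a singular time $T_i$, $h(t)$ converges to $h(T_i)$ strongly in $L^2$ and weakly in $H^1$. Hence $\partial_1u\mp u\times\partial_2u$ converges weakly in $L^2$, and $E_\pm$ cannot jump up. So both quantities are nonincreasing on $[0,\infty)$.

If equality holds in \eqref{threshold}, then $u_0$ is not harmonic, and the energy drops immediately. In all cases, for $t>0$,
\[
E_-(u(t))<8\pi,\qquad E_+(u(t))<8\pi(d+1).
\]
Let $d'$ be the degree after the last singular time. Since $E\ge4\pi|d'|$, the second inequality gives $d'\le d$. The first one says that $\|q\|_2^2<16\pi$. We can therefore apply Theorem \ref{regular} to $u(T_N+1+\cdot)$, and we obtain (i)--(iii) with $k=d'-\deg Q\le d-\deg Q$.
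\end{proof}

\section{Collapse in degree one}\label{sec-one}

It remains to prove the last assertion of Theorem \ref{main}. We use the following rigidity estimate. The lower bound on the mass that we deduce from it is in the spirit of the same paper.

\begin{theo}[Bernand-Mantel, Muratov and Simon \cite{BMS}]\label{rigidity}
There is a universal $C$ such that for every map $u\in\HH$ of degree one, there is a harmonic map $v$ of degree one with $\|\nabla(u-v)\|_2^2\le C(E(u)-4\pi)$.
\end{theo}

\begin{proof}[End of the proof of Theorem \ref{main}]
Let $d=1$ and suppose that there is no singular time. Then $\deg Q+k=1$. Let $\Phi(x)=(2x,1-|x|^2)/(1+|x|^2)$. Every harmonic map of degree one has the form
\[
v(x)=O\,\Phi\Big(\frac{x-y}\lambda\Big),\qquad O\in\mathrm{SO}(3),\quad y\in\R^2,\quad\lambda>0.
\]
Such a map approaches its limit at infinity at the exact rate $1/|x|$, so it is not in $\HH$. Hence $Q\equiv p$, $k=1$ and $\|h(t)\|_2\to0$.

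For large $t$, let $v$ be the map associated with $u(t)$ by Theorem \ref{rigidity}, with centre $y$ and scale $\lambda$. By (iii), $\|\nabla(u(t)-v)\|_2\le Ct^{-1/2}$. For $s\ge1$, consider the annulus $\Omega_s=\{\lambda s<|x-y|<2\lambda s\}$. The first two components of $\Phi$ have mean zero on $B_{2s}\setminus B_s$, and together they have modulus at least $c/s$ there. So $\|v-w\|_{L^2(\Omega_s)}\ge c\lambda$ for every constant $w\in\R^3$. By the Poincar\'e inequality for $u(t)-v$ on $\Omega_s$,
\[
\|h(t)\|_{L^2(\Omega_s)}\ge c\lambda-C\lambda s\,t^{-1/2}.
\]
We square and sum over the dyadic values of $s$ between $1$ and a small multiple of $\sqrt t$. This gives
\[
\lambda^2\log t\le C\|h(t)\|_2^2\longrightarrow0.
\]
On the other hand, $v$ carries a fixed amount of energy on the disc of radius $\lambda$ about $y$, and therefore so does $u(t)$. Thus $\|\nabla u(t)\|_\infty\ge c/\lambda$, and \eqref{collapse} follows.
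\end{proof}

\end{document}
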